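\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{{\Large\bf Landau damping in 3D radial potentials}\\
{\small\bf From H\'enon's isochrone to isotropic spheres of infinite extent:}\\
{\small\bf complex orbits, resonances and relaxation}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
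We prove that H\'enon's isochrone sphere is linearly asymptotically stable as a solution of the gravitational Vlasov--Poisson system. The same holds for Plummer's sphere, and for every cored isotropic equilibrium of finite mass whose distribution function decreases strictly up to the escape energy and satisfies an analyticity and decay condition near that energy. There is no small parameter, no external potential and no symmetry assumption on the perturbation. Up to a stationary part and a rigid motion of the sphere, every perturbation in the energy space scatters to free transport, and its gravitational field tends to zero. The main step excludes undamped modes and singular continuous spectrum. We continue the potential of a mode into the complex domain along orbits with complex apsides. The resonances which accumulate at the escape energy then force it to exchange no energy with hyperbolic orbits, so that its integrals along straight lines vanish.
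\end{abstract}

\tableofcontents

\section{Introduction}

Over many orbital periods, the distribution function $f(t,x,v)$ of a galaxy or a star cluster obeys the Vlasov--Poisson system
\[
\partial_tf+v\cdot\nabla_xf-\nabla\psi\cdot\nabla_vf=0,\qquad \nabla^2\psi=4\pi G\int f\,dv .
\]
These equations are reversible, and yet stellar systems are expected to settle into steady states. H\'enon \cite{Henon} proposed one such state, the isochrone sphere, in which the radial period of a star depends on its energy alone. Simon-Petit, Perez and Duval \cite{SPD} classified all the potentials with this property. Their motivation, pursued numerically in \cite{SPP}, is dynamical: they regard the isochrone as a state in which a cluster comes to rest after its formation. This raises a basic question. Does a disturbed isochrone sphere come back to rest?

Lynden-Bell \cite{LB62,LB67} suggested a mechanism, namely phase mixing and the gravitational analogue of Landau damping. Isotropic equilibria whose distribution function decreases with energy are known to be linearly stable \cite{Antonov,DFB,KS}, and the compactly supported ones are orbitally stable for the nonlinear flow \cite{LMR}. Stability does not imply relaxation, however, because a stable system may oscillate forever \cite{Mathur,HRS,Kunze}. The frequency of such an oscillation could even be embedded in the continuous spectrum.

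Had\v zi\'c, Rein, Schrecker and Straub \cite{HRSS} excluded these modes, and obtained damping in time average, for radial perturbations of shells of small mass around a fixed point mass. Had\v zi\'c and Schrecker \cite{HS} obtained decay rates in that perturbative setting. Without smallness, Moreno, Rioseco and Van Den Bosch \cite{MRV} identified the absolutely continuous spectrum by a trace class argument. In plane symmetry, Weder \cite{Weder} proved damping and scattering for data in the absolutely continuous subspace, and confined the embedded singular spectrum to a closed null set. Related results for one-dimensional plasmas can be found in \cite{Despres,HM,WederBGK}. To our knowledge, damping has not been established for any isolated self-gravitating equilibrium in three dimensions. Numerical work shows that self-gravity is far from negligible in this question: spheres sustain very weakly damped dipole waves \cite{Weinberg}, with complex frequency close to $0.0143-0.0014\,i$ for the isochrone in its natural units \cite{FP}.

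We answer the question at the linear level, for the isochrone and for a large class of spheres of infinite extent. Theorem~\ref{thm:main} states that every perturbation in the energy space, radial or not, is asymptotically the sum of a stationary solution, a rigid motion of the sphere and a freely transported remainder whose field tends to zero. For the isochrone and Plummer spheres, Antonov's operator is purely absolutely continuous apart from its kernel (theorem~\ref{thm:spectrum}). We need neither monotonicity of the periods nor any spectral hypothesis.

The reason for damping lies in the halo. Wide orbits obey Kepler's third law asymptotically, so every frequency $\omega\ne0$ resonates with infinitely many families of orbits, whose energies accumulate at the escape energy. An undamped mode can exchange no energy with any of them. We show that this property extends \emph{across} the escape energy to hyperbolic orbits, although these carry no stars. At high energy they become straight lines, and an Abel inversion shows that the mode has no field.

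Several tools are borrowed. Complex dilations come from the theory of Schr\"odinger operators \cite{AC,Simon79}, where they were combined with Phragm\'en--Lindel\"of arguments to exclude positive eigenvalues \cite{Simon74}. We also use Lax's duality argument for symmetrizable operators \cite{Lax}, Watson's uniqueness principle for asymptotic series \cite{Watson} and, as in \cite{MRV}, trace class scattering theory. The description of an orbit as a chord is that of \cite{Henon,SPD}.

Section~\ref{sec:lin} sets up the linear problem and states the main theorem. Section~\ref{sec:orbits} is geometric and constructs orbits with complex apsides. In section~\ref{sec:modes} we use them to exclude undamped modes and we prove the theorem. Section~\ref{sec:appl} treats Antonov's operator and the classical models. Three appendices contain auxiliary results.

\section{The linearized stellar system}\label{sec:lin}

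\subsection{Extended isotropic spheres}

We choose units in which $G$ and the total mass are equal to $1$. Let $\psi\in C^2(\mathbb R^3)$ be a radial potential which tends to $0$ at infinity. A star has energy $\xi=\frac12|v|^2+\psi(r)$ and angular momentum $\Lambda=|x\times v|$, where $r=|x|$.

\begin{definition}\label{def:sphere}
An \emph{extended isotropic sphere} is a steady state $f_0=F(\xi)$, with density $\rho_0=\int f_0\,dv$ of total mass $1$ and $\nabla^2\psi=4\pi\rho_0$, such that:
\begin{enumerate}
\item $F$ vanishes for $\xi\ge0$, is of class $C^1$ on $[\psi(0),0]$, and $w:=-F'>0$ on $[\psi(0),0)$;
\item for some $\kappa>0$, $\xi_0>0$ and $\beta_0>\pi/6$, the function $w$ extends holomorphically to the sector $\{0<|\xi|<\xi_0,\ |\arg(-\xi)|<\beta_0\}$, where $|w(\xi)|\le C|\xi|^{1/2+\kappa}$.
\end{enumerate}
\end{definition}

The second condition only concerns weakly bound stars. We may and do assume that $\kappa<1$ and $\beta_0\le\pi/4$. Integration over velocities gives $\rho_0=\varrho(-\psi)$ and $W:=\int w\,dv=\varrho'(-\psi)$, where
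\begin{equation}\label{eq:varrho}
\varrho(y)=\frac{8\sqrt2\,\pi}{3}\,y^{5/2}\int_0^1w(-sy)(1-s)^{3/2}ds .
\end{equation}
Hence $\rho_0=O((1+r)^{-3-\kappa})$ and $W=O((1+r)^{-2-\kappa})$. The exponent $1/2$ in the definition is thus the borderline for finite mass. We also have $\int w\,v_jv_k\,dv=\rho_0\delta_{jk}$.

Write a perturbation of $f_0$ as $w(\xi)g$. The linearized system is
\begin{equation}\label{eq:lin}
\partial_tg+D(g+U_g)=0,\qquad \nabla^2U_g=4\pi\int wg\,dv,\qquad D=v\cdot\nabla_x-\nabla\psi\cdot\nabla_v .
\end{equation}
Its energy space is $H=L^2(\{\xi<0\},w\,dx\,dv)$, on which free transport $e^{-tD}$ is unitary. The subspace $H_1=(\ker D)^\perp$ is the closure of the range of $D$. It consists of the dynamically accessible perturbations.

Some solutions of \eqref{eq:lin} cannot decay. There are stationary ones. There are also the solutions $(x_0+tV)\cdot\nabla\psi+V\cdot v$, which describe the sphere in uniform motion with its center at $x_0+tV$. Our main result is that stationary solutions and motions of the center are the only obstructions to damping.

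\begin{theorem}\label{thm:main}
Consider an extended isotropic sphere. Let $g(t)$ be the solution of \eqref{eq:lin} with an arbitrary initial value $g_{\rm in}\in H$, and let $V=\int v\,wg_{\rm in}\,dx\,dv$ be its momentum. There exist a stationary solution $g_\infty\in H$, a profile $g_+\in H_1$ and a $C^1$ curve $x_c(t)$ with $\dot x_c(t)\to V$ such that, as $t\to+\infty$,
\begin{gather}
\big\|g(t)-g_\infty-x_c(t)\cdot\nabla\psi-V\cdot v-e^{-tD}g_+\big\|_H\longrightarrow0,\label{eq:scat}\\
\big\|\nabla\big(U_{g(t)}-U_{g_\infty}+x_c(t)\cdot\nabla\psi\big)\big\|_{L^2(\mathbb R^3)}\longrightarrow0.\label{eq:damp}
\end{gather}
If $g_{\rm in}\in H_1$, then $g_\infty=0$. If $g_{\rm in}$ has no dipole component, then $V=0$ and $x_c=0$.
\end{theorem}

Here rotations act simultaneously on $x$ and $v$. They split $H$ into components of degree $l=0,1,2,\dots$, and the dipole component is that of degree $1$. The proof is completed in sec.~\ref{sec:proof}.

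\subsection{General properties of the linear flow}

We use complex scalars, and scalar products are linear in their first argument. Let $X=\dot H^1(\mathbb R^3)$, with $\|U\|_X^2=\frac1{4\pi}\int|\nabla U|^2dx$. Let $J:X\to H$ be the map which regards a potential as a function on phase space. Poisson's equation means that $U_g=-J^*g$, so \eqref{eq:lin} reads
\begin{equation}\label{eq:PL}
i\partial_tg=PLg,\qquad P=-iD=P^*,\qquad L=1-JJ^* .
\end{equation}
All these operators commute with rotations. Given a real spherical harmonic $Y$ of degree $l$, normalized in $L^2(\mathbb S^2)$, we denote by $X_Y$ the space of potentials $u(r)Y(x/r)$ in $X$. We identify such a potential with $u$. The scalar product of $X_Y$ is $B(u,\bar\chi)$, where $B$ is the symmetric bilinear form
\[
B(u,\chi)=\frac1{4\pi}\int_0^\infty\big(r^2u'\chi'+l(l+1)u\chi\big)\,dr .
\]

\begin{lemma}\label{lem:basic}
The operator $J$ is compact, and it is Hilbert--Schmidt in each degree $l$. Its range lies in $\dom P$, and $PJ$ is bounded. The functions $\partial_j\psi$ and $v_j$ belong to $H_1\cap\dom P$, and
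\[
L\partial_j\psi=0,\qquad Lv_j=v_j,\qquad Dv_j=-\partial_j\psi .
\]
\end{lemma}

\begin{proof}
The reproducing kernel of $X_Y$ is $\frac{4\pi}{2l+1}\min(r,s)^l\max(r,s)^{-l-1}$. Therefore
\begin{equation}\label{eq:point}
|u(r)|^2\le\frac{4\pi}{(2l+1)r}\|u\|_X^2,
\end{equation}
and the squared Hilbert--Schmidt norm of $J$ on $X_Y$ is $\frac{4\pi}{2l+1}\int_0^\infty rW\,dr$. This is finite and tends to $0$ as $l\to\infty$, so $J$ is compact. For test functions, and then by density, $\|DJU\|_H^2=\int\rho_0|\nabla U|^2dx$.

Differentiating Poisson's equation gives $-\nabla^2\partial_j\psi=4\pi W\partial_j\psi$, that is, $L\partial_j\psi=0$. The function $v_j$ has norm $1$ in $H$. It is odd in $v$, so $J^*v_j=0$. Its time average vanishes on every bound orbit, so $v_j\in H_1$ by the mean ergodic theorem. Finally $\partial_j\psi=-Dv_j\in H_1$.
\end{proof}

In particular $PL$ is a bounded perturbation of $P$, and \eqref{eq:PL} defines a strongly continuous group on $H$. Let $\cN$ be the span of the $\partial_j\psi$, let $H_2=H_1\ominus\cN$, and let $\Pi$ be the orthogonal projection onto $H_2$. The next lemma is the classical stability theorem of \cite{Antonov,DFB,KS}. Appendix~\ref{app:antonov} proves it in the form we need.

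\begin{lemma}\label{lem:antonov}
The operator $M=\Pi L|_{H_2}$ satisfies $M\ge c$ for some $c>0$.
\end{lemma}

Since $\cN$ is a finite-dimensional subspace of $\dom P$, the operator $\Pi P|_{H_2}$ is self-adjoint. Consequently
\[
S=\Pi PM,\qquad \dom S=H_2\cap\dom P,
\]
is self-adjoint on $H_2$ for the equivalent scalar product $\langle M\cdot,\cdot\rangle$. All spectral notions for $S$ refer to this product. For $g\in H_2$ we have $Lg\perp\cN$, hence $Lg-Mg\in\ker P$. It follows that
\begin{equation}\label{eq:SN}
PLg=Sg+Ng\qquad(g\in\dom S),
\end{equation}
where $N:H_2\to\cN$ is the bounded operator defined by $\langle Ng,\partial_j\psi\rangle=\langle g,LP\partial_j\psi\rangle$. Moreover $Sg=0$ if and only if $PMg\in\cN$. By lemma~\ref{lem:basic}, this gives $\ker S=\operatorname{span}(v_1,v_2,v_3)$.

\section{The geometry of complex orbits}\label{sec:orbits}

\subsection{H\'enon's chords}

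Put $h(r)=-r^2\psi(r)$. Since $0\le r^2\psi'\le-r\psi\le1$, we have $-r\psi\le h'\le-2r\psi$. Thus $h'\asymp\min(1,r)$, and $h'\to1$ at infinity. Along the outward half of an orbit, the time and the polar angle satisfy
\begin{equation}\label{eq:dt}
dt=\frac{r\,dr}{\sqrt{Q(r)}},\qquad d\varphi=\frac{\Lambda}{r^2}\,dt,\qquad Q(r)=2\xi r^2+2h(r)-\Lambda^2 .
\end{equation}

H\'enon's curve $r\mapsto(2r^2,2r^2\psi)$ is the graph of a function whose second derivative is $(\psi'/r+4\pi\rho_0)/8>0$. An orbit corresponds to a chord of this convex curve, with slope $\xi$ and intercept $-\Lambda^2$. Bound orbits which are neither radial nor circular are therefore parametrized by their periastron $p$ and apoastron $a$, subject only to $0<p<a$. We write $f[p,r]=(f(r)-f(p))/(r-p)$ for divided differences and set
\[
\sigma_p(r)=\frac{r+p}{h[p,r]} .
\]
The chord between $p$ and $r$ has slope $-1/\sigma_p(r)$, so $\sigma_p$ is positive and increasing. From $Q(p)=0$ we obtain, for bound and unbound orbits alike,
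\begin{equation}\label{eq:Qp}
\Lambda^2=2h(p)+2\xi p^2,\qquad Q(r)=2\big(h(r)-h(p)\big)\big(1+\xi\sigma_p(r)\big).
\end{equation}
If also $Q(a)=0$, then
\begin{equation}\label{eq:Qpa}
\xi=-\frac1{\sigma_p(a)},\qquad Q(r)=2(r-p)(a-r)\,q,\qquad (a+p)\,q=h[p,r]\,h[p,a]\,\sigma_p[r,a].
\end{equation}
The radial period is $\tau_r=2\int_p^adt$ and the azimuthal increment is $\Delta\varphi=2\int_p^ad\varphi$.

\subsection{Orbits with complex apsides}

Fix angles $\pi/6<\beta<\beta_1<\beta_2<\beta_0$. By lemma~\ref{lem:halo} of appendix~\ref{app:halo}, $h$ is holomorphic for $|\arg r|<\beta_2$ and $|r|$ large, where
\begin{equation}\label{eq:hasym}
h(r)=r+O(|r|^{1-\kappa}).
\end{equation}
Let $\eps>0$ be small. By Cauchy's estimates we can choose $R_1>1$ such that, with $\Sigma_1=\{R_1+se^{i\theta}:s\ge0,\ |\theta|\le\beta_1\}$,
\[
|h'-1|+|rh''|\le\eps\quad\text{on }[R_1/2,R_1]\cup\Sigma_1,\qquad \int_0^{R_1}|h'-1|\,dr\le\eps R_1 .
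\]
In the rest of this section, the constants in the $O$ terms containing $\eps$ depend only on $\beta$ and $\beta_1$.

\begin{lemma}\label{lem:kepler}
For $p\in[0,R_1]\cup\Sigma_1$ and $r,a\in\Sigma_1$, each of $h[p,r]$, $\sigma_p'(r)$ and $(a+p)q$ is $1+O(\eps)$.
\end{lemma}

\begin{proof}
Join $p$ to $r$ by a segment if $p\in\Sigma_1$, and through $R_1$ otherwise. This path has length at most $2|r-p|$, and integrating $h'-1$ along it gives the first claim. Next,
\[
\sigma_p'(r)=\frac1{h[p,r]}-\frac{r+p}{r-p}\,\frac{h'(r)-h[p,r]}{h[p,r]^2}.
\]
If $|r-p|\ge|r|/2$, then $|r+p|\le5|r-p|$ and the last term is $O(\eps)$. Otherwise $|h''|\le2\eps/|r|$ on the path, so $h'(r)-h[p,r]=O(\eps|r-p|/|r|)$, with the same conclusion. As $\Sigma_1$ is convex, $\sigma_p[r,a]=1+O(\eps)$, and \eqref{eq:Qpa} gives the third claim.
\end{proof}

Let $R\ge4R_1$ be large. For $p\in(0,R_1]\cup\Sigma_1$ and $a\in\Sigma_1$ with $|a|\ge R/2$, we \emph{define} $\xi$, $\Lambda^2$ and $Q$ by \eqref{eq:Qp} and \eqref{eq:Qpa}. Then
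\begin{equation}\label{eq:xi}
\xi=-\frac{1+O(\eps)}{a+p},\qquad \partial_a\xi=\frac{1+O(\eps)}{(a+p)^2},
\end{equation}
so $\xi$ lies in the sector where $w$ is holomorphic. If $p\in\Sigma_1$, we have $\Lambda^2=2pa(1+O(\eps))/(a+p)$. This follows from \eqref{eq:Qp} when $|p|\le|a|$, and from $\Lambda^2=2h(a)+2\xi a^2$ otherwise. If $p\le R_1$, we have $\Lambda^2=2h(p)(1+\xi/|\psi(p)|)$ with $|\xi/\psi(p)|\le1/2$. In both cases the principal root $\Lambda$ is holomorphic, and $|\Lambda|^2\lesssim|pa/(a+p)|$.

We join $p$ to $a$ by one of two kinds of path. The first is the segment $[p,a]$, when $p\in\Sigma_1$. The second is a broken line $[p,p']\cup[p',a]$, with $p\le p'$ real, $p'\ge R_1$ and $|\arg(a-p')|\le\beta_1$. On the part of the path contained in $\Sigma_1$, formula \eqref{eq:dt} becomes
\begin{equation}\label{eq:dtc}
dt=e^{E}\,\frac{r\sqrt{a+p}\;dr}{\sqrt{2(r-p)(a-r)}},\qquad E=-\tfrac12\log\big((a+p)q\big)=O(\eps).
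\end{equation}
On a segment, $dr/\sqrt{(r-p)(a-r)}$ is a positive measure of mass $\pi$. On a broken line we take the principal root. On the part $p\le r\le R_1$ we use \eqref{eq:Qp} instead. There $\sigma_p(r)\le3R_1$, so $|\xi\sigma_p(r)|\le1/2$, $|Q|\asymp r^2-p^2$ and $|\Lambda|\lesssim p$. The variations of $t$ and $\varphi$ on that part are thus bounded independently of $p$, $a$ and $R$.

Recall the Keplerian integrals
\[
\int_p^a\frac{r\,dr}{\sqrt{(r-p)(a-r)}}=\frac\pi2(a+p),\qquad \int_p^a\frac{\sqrt{pa}\;dr}{r\sqrt{(r-p)(a-r)}}=\pi .
\]
On our paths, the moduli of these integrands are comparable to the integrands obtained by replacing $p,r,a$ by their real parts. Hence, for a constant $C_1$ independent of $R$,
\begin{equation}\label{eq:third}
\int_p^a|d\varphi|\le C_1,\qquad |\tau_r-\tau_{\rm ke}|\le O(\eps)|\tau_{\rm ke}|+C_1,\qquad \tau_{\rm ke}:=\frac\pi{\sqrt2}(a+p)^{3/2}.
\end{equation}
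This is Kepler's third law for wide complex orbits. By Cauchy's theorem, $\tau_r$ and $\Delta\varphi$ do not depend on the chosen path. They are holomorphic in $a$, and also in $p$ when $p\in\Sigma_1$.

From now on both apsides lie on one of the contours
\[
\Gamma_\theta=(0,R]\cup\{R+se^{i\theta}:s\ge0\},\qquad 0\le\theta\le\beta,
\]
oriented from $0$ to infinity, and the orbit follows this contour. We put $\Sigma=\{R+se^{i\theta}:s\ge0,\ 0\le\theta\le\beta\}$. The next lemma shows that bending the contour removes the resonances without creating exponential growth.

\begin{lemma}\label{lem:phase}
Given $\omega>0$ and $l\ge0$, one can fix $\eps$, $R_1$, $R$ and $C,c>0$ with the following properties. Let $z=\omega+i\delta$ with $0\le\delta\le\eps\omega$, and let $m$ be an integer with $|m|\le l$. Let $p$ precede $a$ on $\Gamma_\theta$, with $a\in\Sigma$, and put $Z=z\tau_r+m\Delta\varphi$. Then:
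\begin{enumerate}
\item $\Im\int(z\,dt+m\,d\varphi)\ge-C$ over every subarc of $\Gamma_\theta$ between $p$ and $a$;
\item $\Im Z\ge c(\delta+\Im a)$;
\item $c|a|^{1/2}\le\Re(e^{i\theta}\partial_aZ)\le C|a|^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{1.} The term in $d\varphi$ is bounded by \eqref{eq:third}. On the part $|r-R|\le R$ of the contour, the variation of $t$ is bounded in terms of $R$. This is seen on \eqref{eq:dtc}, using $|a-r|\asymp|a|$ when $|a|\ge4R$.

Suppose now that $r$ lies on the ray and $|r-R|\ge R$. Replace each of the points $\zeta\in\{p,r,a\}$ which lies on the ray by $R+e^\lambda|\zeta-R|$. Then $E$ becomes a holomorphic function of $\lambda$ in the strip $|\Im\lambda|<\beta_1$. It is $O(\eps)$, and real for real $\lambda$. At $\lambda=i\theta$, Cauchy's estimate gives $\Im E=O(\eps\theta)$. Thus
\[
\arg dt=\arg r+\tfrac12\arg(a+p)+\tfrac12\big(\theta-\arg(r-p)\big)+O(\eps\theta).
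\]
The first term lies in $[\theta/2,\theta]$, and each of the next two in $[0,\theta/2]$. Since $0\le\arg z\le\eps$, we get $0\le\arg(z\,dt)<\pi$ for small $\eps$.

\emph{2.} Put $\mathcal E=\omega(\tau_r-\tau_{\rm ke})+m\Delta\varphi$. By \eqref{eq:third}, we can take $R$ so large that $\tau_r=\tau_{\rm ke}(1+O(\eps))$ and $\mathcal E=O(\eps\omega|a+p|^{3/2})$ on their whole domain of definition. Around each $\zeta\in\Sigma$, a disc of radius comparable to $|\zeta|$ lies in $\Sigma_1\cap\{|r|\ge R/2\}$. For our pairs $(p,a)$ this gives
\[
\partial_a\mathcal E=O(\eps\omega|a|^{1/2}),\qquad \partial_p\mathcal E=O(\eps\omega|a|^{3/2}/|p|)\quad\text{if }p\in\Sigma .
\]
Integrate along the segment from $(\Re p,\Re a)$, where $\mathcal E$ is real, to $(p,a)$. Since $\Im p/|p|\le\Im a/|a|$, we find $\Im\mathcal E=O(\eps\omega|a|^{1/2}\Im a)$. On the other hand $\Im(a+p)^{3/2}\ge|a|^{1/2}\Im a$, and $\Re\tau_r\ge c$ because $3\beta/2<\pi/2$. The claim follows from $Z=\omega\tau_{\rm ke}+\mathcal E+i\delta\tau_r$.

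\emph{3.} The same estimates give $\partial_aZ=\omega\,\partial_a\tau_{\rm ke}\,(1+O(\eps))$, and the argument of $e^{i\theta}\partial_a\tau_{\rm ke}$ lies in $[0,3\beta/2]$.
\end{proof}

\section{Undamped modes and resonances}\label{sec:modes}

\subsection{Modes and quasi-modes}

An undamped mode is a solution of $PLg=\omega g$ with $\omega$ real and nonzero. To treat the singular continuous spectrum at the same time, we consider approximate modes.

\begin{theorem}\label{thm:nomode}
Let $\omega\in\mathbb R\setminus\{0\}$ and $\delta_n\downarrow0$. Suppose that $g_n\in\dom P$ satisfy
\begin{equation}\label{eq:quasi}
\|g_n\|_H=o(\delta_n^{-1/2}),\qquad \|PLg_n-\omega g_n\|_H=o(\delta_n^{1/2}),
\end{equation}
and that $U_n=U_{g_n}$ converges in $X$ to $U$. Then $U=0$.
\end{theorem}

The proof runs until the end of sec.~\ref{sec:hyp}. We begin with some reductions. Complex conjugation changes the sign of $\omega$, so we take $\omega>0$. The antiunitary involution $\mathsf Cg(x,v)=\overline{g(x,-v)}$ commutes with $P$ and $L$, and $U_{\mathsf Cg}=\overline{U_g}$. By considering $g_n+\mathsf Cg_n$ and $i(g_n-\mathsf Cg_n)$, we may suppose that $U_n$ is real.

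For $\Im z>0$, introduce the response operator of linear stellar dynamics (see \cite[chap.~5]{BT}),
\[
K(z)=J^*\big(1+z(P-z)^{-1}\big)J .
\]
Both $K(z)$ and $J^*|P-z|^{-2}J$ commute with rotations, so they preserve each $X_Y$ by Schur's lemma. The symmetry $\mathsf C$ gives $B(K(z)u,\chi)=B(u,K(z)\chi)$.

Put $z_n=\omega+i\delta_n$ and $e_n=(PL-z_n)g_n=o(\delta_n^{1/2})$. As $Lg_n=g_n+JU_n$, we have $(P-z_n)Lg_n=e_n-z_nJU_n$. Hence
\[
z_n(P-z_n)^{-1}JU_n=(P-z_n)^{-1}e_n-Lg_n,\qquad U_n-K(z_n)U_n=-J^*(P-z_n)^{-1}e_n .
\]
Fix $Y$, and let $u_n\to u$ be the components of $U_n$ and $U$ in $X_Y$. They are real, and we must show that $u=0$. The first identity gives
\begin{equation}\label{eq:Q1}
\delta_n\|(P-z_n)^{-1}Ju_n\|_H^2\longrightarrow0 .
\end{equation}
The second gives $|B(u_n-K(z_n)u_n,\chi)|\le\|e_n\|\,\|(P-z_n)^{-1}J\chi\|$ for $\chi\in X_Y$. Moreover
\[
\delta_n\|(P-z_n)^{-1}J\chi\|_H^2=\Im\frac{B(K(z_n)\chi,\bar\chi)-\|J\chi\|_H^2}{z_n}.
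\]
Therefore
\begin{equation}\label{eq:Q2}
B(u_n-K(z_n)u_n,\chi)\longrightarrow0\quad\text{whenever }B(K(z_n)\chi,\bar\chi)\text{ is bounded}.
\end{equation}
We now fix the parameters of lemma~\ref{lem:phase} for this $\omega$ and this degree $l$. All further constants may depend on them.

\subsection{The response of the halo}

Write the Legendre polynomial as $P_l(\cos\varphi)=\sum_m\alpha_me^{im\varphi}$. The sum is over $m=-l,-l+2,\dots,l$, all the $\alpha_m$ are positive, and $\sum\alpha_m=1$.

We first compute the density $\int w\,(1+z(P-z)^{-1})Ju\,dv$ for $\Im z>0$. Insert $(P-z)^{-1}=i\int_0^\infty e^{izt}e^{-tD}dt$, change $v$ into $-v$, and average over the rotations about $x$. This average replaces $Y(x(t)/r(t))$ by $P_l(\cos\varphi(t))Y(x/r)$, where $\varphi(0)=0$. After an integration by parts in $t$, the density equals $\rho_z[u](r)Y(x/r)$, with
\[
\rho_z[u](r)=-\sum_m\alpha_m\int w\,dv\int_0^\infty e^{izt}\,d\big(u(r(t))e^{im\varphi(t)}\big).
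\]
For each sign of the radial velocity, \eqref{eq:Qp} gives
\[
dv=\frac{\pi\,d\Lambda^2d\xi}{r\sqrt{Q(r)}},\qquad d\Lambda^2d\xi=2\big(h'(p)+2\xi p\big)\,\partial_a\xi\;dp\,da .
\]
Summing over successive radial periods, we obtain
\begin{equation}\label{eq:rho}
\rho_z[u](r)=-\frac{2\pi}r\sum_{m,\pm}\alpha_m\int_0^r\!dp\int_r^\infty\!da\,
\frac{w(\xi)\big(h'(p)+2\xi p\big)\partial_a\xi}{\sqrt{Q(r)}\,(1-e^{iZ})}\oint_\pm e^{i(zt+m\varphi)}(du+imu\,d\varphi).
\end{equation}
The loop $\oint_+$ is $r\to a\to p\to r$, and $\oint_-$ is $r\to p\to a\to r$. Both start with $t=\varphi=0$. The sign of $\sqrt Q$ is reversed on inward arcs, so an arc gives the same increments of $t$ and $\varphi$ in both directions.

Let $\cA$ be the Banach space of those $u\in X_Y$ whose restriction to $[R,\infty)$ extends holomorphically to the interior of $\Sigma$, with $u$ and $u'$ continuous on $\Sigma$ and
\[
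\|u\|_{\cA}=\|u\|_X+\sup_\Sigma\big(|r|^{1-\kappa/2}|u|+|r|^{2-\kappa/2}|u'|\big)<\infty .
\]
Let $X_R\subset X_Y$ consist of the functions which vanish on $(0,R]$, and let $\cA_0=\cA\cap X_R$. For $u\in\cA$ and $r\in\Sigma\setminus\{R\}$, we define $\rho_z[u](r)$ by \eqref{eq:rho}, taking all the integrals along the contour $\Gamma_\theta$ through $r$. In the next two lemmas, $u$ is an arbitrary element of $\cA$ and $z=\omega+i\delta$ with $0\le\delta\le\eps\omega$.

\begin{lemma}\label{lem:rho}
The function $\rho_z[u](r)$ is continuous in $(\delta,r)$ where $\delta+\Im r>0$. It is holomorphic in the interior of $\Sigma$, and
\begin{equation}\label{eq:rhobound}
|\rho_z[u](r)|\le C\|u\|_{\cA}\,|r|^{-3-\kappa/2}\big(1+(\delta+\Im r)^{-3/4}\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\|u\|_{\cA}=1$. A loop has three arcs, so $e^{i(zt+m\varphi)}$ is bounded on it by lemma~\ref{lem:phase}. Using \eqref{eq:third}, we get
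\[
\Big|\oint_\pm\Big|\lesssim\int_p^a\big(|du|+|u||d\varphi|\big)\lesssim|p|^{-1+\kappa/2}.
\]
For $p<R$ we used here \eqref{eq:point} and $\int_p^R|u'|\,dr\lesssim p^{-1/2}$. By \eqref{eq:xi} and lemma~\ref{lem:kepler},
\[
\left|\frac{w(\xi)(h'(p)+2\xi p)\partial_a\xi}{\sqrt{Q(r)}}\right|\lesssim\frac{|a|^{-2-\kappa}}{|r-p|^{1/2}|a-r|^{1/2}} .
\]
For $\Im Z\ge0$, the quantity $|1-e^{iZ}|$ is at least $1-e^{-\Im Z}$, and also at least $|\sin\frac12\Re Z|$. Lemma~\ref{lem:phase} thus gives
\[
|1-e^{iZ}|^{-1}\lesssim\big(1+(\delta+\Im r)^{-3/4}\big)\,|\sin\tfrac12\Re Z|^{-1/4}.
\]
Write $a=r+se^{i\theta}$. On each unit interval in $s$, the derivative of $\Re Z$ is comparable to a constant which is bounded below. The integral of $|\sin\frac12\Re Z|^{-3/4}$ over such an interval is therefore uniformly bounded. H\"older's inequality on each interval, with exponents $3/2$ and $3$, yields
\[
\int_0^\infty s^{-1/2}(|r|+s)^{-2-\kappa}|\sin\tfrac12\Re Z|^{-1/4}ds\lesssim|r|^{-3/2-\kappa}.
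\]
Finally $\int_0^r|p|^{-1+\kappa/2}|r-p|^{-1/2}|dp|\lesssim|r|^{-1/2+\kappa/2}$. Together with the factor $1/r$ in \eqref{eq:rho}, this proves \eqref{eq:rhobound}.

Parametrize every point of the ray as $R+s(r-R)$ with $s\ge0$. The domains of integration are then fixed, and the integrands are continuous in $(\delta,r)$ and holomorphic for interior $r$. The denominator $1-e^{iZ}$ is locally bounded below where $\delta+\Im r>0$. Dominated convergence gives the remaining claims.
\end{proof}

We now solve Poisson's equation outside the ball of radius $R$. With $\rho=\rho_z[u]$, set $\cK_zu=0$ on $(0,R]$ and, for $r\in\Sigma$,
\begin{equation}\label{eq:green}
\cK_zu(r)=\frac{4\pi}{2l+1}\left[\frac1{r^{l+1}}\int_R^rs^{l+2}\rho\,ds+r^l\int_r^\infty s^{1-l}\rho\,ds-\frac{R^{2l+1}}{r^{l+1}}\int_R^\infty s^{1-l}\rho\,ds\right].
\end{equation}
The integrals to infinity are taken in the direction $e^{i\beta}$. The integral from $R$ to $r$ follows the upper edge of $\Sigma$ and then descends vertically to $r$.

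\begin{lemma}\label{lem:K}
The operators $\cK_z:\cA\to\cA_0$ are compact and uniformly bounded, and $\cK_z\to\cK_\omega$ strongly as $\delta\to0$. For $\delta>0$,
\begin{equation}\label{eq:KK}
B(K(z)u,\chi)=B(\cK_zu,\chi)\qquad(u\in\cA,\ \chi\in X_R).
\end{equation}
Moreover $\cK_zu=c_0/r+O(|r|^{-1-\kappa/2})$ on $\Sigma$, where the constant $c_0$ vanishes if $l\ge1$.
\end{lemma}

\begin{proof}
The paths in \eqref{eq:green} are transverse to the real axis, so the singularity $(\Im s)^{-3/4}$ is integrable along them. Inserting \eqref{eq:rhobound} gives the stated expansion. For $l=0$ one first writes $\int_R^r=\int_R^\infty-\int_r^\infty$.

When \eqref{eq:green} is differentiated, the terms containing $\rho(r)$ cancel. Thus $|\cK_zu|\lesssim|r|^{-1}$ and $|(\cK_zu)'|\lesssim|r|^{-2}$, uniformly in $\delta$ and in $\|u\|_{\cA}\le1$. Two points $r_1,r_2\in\Sigma$ at distance $d\le1$ can be joined through $r_1+de^{i\beta}$ and $r_2+de^{i\beta}$, and $\int(\Im s)^{-3/4}|ds|\lesssim d^{1/4}$ on this path. Hence the functions $\cK_zu$ and their derivatives are equicontinuous on compact subsets of $\Sigma$. They decay faster than the weights of $\cA$ require. By the Arzel\`a--Ascoli theorem they form a relatively compact subset of $\cA_0$. Dominated convergence gives $\cK_zu\to\cK_\omega u$ pointwise, hence in $\cA_0$.

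If $\delta>0$ and $r$ is real, the paths can be moved to the real axis. Then \eqref{eq:green} is the usual Green formula with a Dirichlet condition at $R$, and both sides of \eqref{eq:KK} equal $\int_R^\infty\rho_z[u]\chi\,r^2dr$.
\end{proof}

\subsection{A mode is analytic in the halo}

We return to the limit $u$ of the quasi-modes.

\begin{proposition}\label{prop:analytic}
The function $u$ belongs to $\cA$, and $u=c_0/r+O(|r|^{-1-\kappa/2})$ on $\Sigma$. The constant $c_0$ is real, and it vanishes if $l\ge1$.
\end{proposition}

\begin{proof}
Let $u^\flat$ be equal to $u$ on $(0,R]$ and to the harmonic profile $u(R)(R/r)^{l+1}$ beyond $R$. Put $u^\sharp=u-u^\flat$, and split $u_n$ in the same way. Then $u_n^\flat\to u^\flat$ in $\cA$, $u_n^\sharp\to u^\sharp$ in $X_R$, and $B(u_n^\flat,\chi)=0$ for $\chi\in X_R$.

By lemma~\ref{lem:K}, every $\chi\in\cA_0$ is admissible in \eqref{eq:Q2}. By symmetry,
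\[
B(K(z_n)u_n,\chi)=B(\cK_{z_n}u_n^\flat,\chi)+B(u_n^\sharp,\cK_{z_n}\chi).
\]
Passing to the limit, we obtain
\begin{equation}\label{eq:weak}
B\big(u^\sharp,(1-\cK_\omega)\chi\big)=B(\cK_\omega u^\flat,\chi)\qquad(\chi\in\cA_0).
\end{equation}

We next observe that no nonzero $f\in X_R$ is $B$-orthogonal to $\cA_0$. Indeed, formula \eqref{eq:green} with $\rho=r^{-j}$, $j\ge4$, defines elements of $\cA_0$. Testing against them gives $\int_R^\infty fr^{2-j}dr=0$ for all $j\ge4$, and Weierstrass' theorem in the variable $1/r$ gives $f=0$.

The rest is Lax's argument. On $\cA_0$, the operator $\cK_\omega$ is compact, and it is $B$-symmetric as a limit of $B$-symmetric operators. Let $\mathcal Z$ and $\mathcal R$ be the kernel and range of $1-\cK_\omega$ on $\cA_0$. Then $\dim\mathcal Z=\operatorname{codim}\mathcal R<\infty$. The forms $B(\zeta,\cdot)$ with $\zeta\in\mathcal Z$ vanish on $\mathcal R$ and depend injectively on $\zeta$. By counting dimensions, they are all the linear forms which vanish on $\mathcal R$.

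Taking $\chi\in\mathcal Z$ in \eqref{eq:weak} now shows that $\cK_\omega u^\flat=(1-\cK_\omega)f$ for some $f\in\cA_0$. Then $B(u^\sharp-f,\cdot)$ vanishes on $\mathcal R$, so it equals $B(\zeta,\cdot)$ on $\cA_0$ for some $\zeta\in\mathcal Z$. By the observation above, $u^\sharp=f+\zeta\in\cA_0$. Hence $u\in\cA$ and $u^\sharp=\cK_\omega u$. The expansion follows from lemma~\ref{lem:K}, and $c_0$ is real because $u$ is real on the real axis.
\end{proof}

\subsection{From resonant orbits to hyperbolic orbits}\label{sec:hyp}

From here on $m\in\{0,1\}$ has the parity of $l$, and $t$ and $\varphi$ are measured from the periastron. We first express the absence of energy exchange with resonant stars.

\begin{lemma}\label{lem:res}
For almost every $p>0$, there is a sequence of real orbits with periastron $p$ and energies $\xi_j\uparrow0$ on which
\begin{equation}\label{eq:res}
\omega\tau_r+m\Delta\varphi\in2\pi\mathbb Z\qquad\text{and}\qquad\int_p^au(r)\cos(\omega t+m\varphi)\,dt=0 .
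\end{equation}
\end{lemma}

\begin{proof}
Along an orbit, $u(r(t))e^{im\varphi(t)}=\sum_{k\in\mathbb Z}\hat u_ke^{-i\nu_kt}$, where
\[
\nu_k=\frac{2\pi k-m\Delta\varphi}{\tau_r},\qquad \hat u_k=\frac2{\tau_r}\int_p^au\cos(\nu_kt+m\varphi)\,dt .
\]
Define $\hat u_{n,k}$ in the same way from $u_n$. To compute the norm in \eqref{eq:Q1}, average over the orientations of the orbit with the addition theorem for spherical harmonics. Then integrate over the starting point with Parseval's identity. The result is a sum of nonnegative terms, one for each $k$ and each azimuthal number. Keeping one of them, we get
\[
\pi\alpha_m\iint\frac{\delta_n\,|\hat u_{n,k}|^2}{(\omega-\nu_k)^2+\delta_n^2}\,w\,\tau_r\,d\xi\,d\Lambda^2\le\delta_n\|(P-z_n)^{-1}Ju_n\|_H^2\longrightarrow0 .
\]
Use $(p,\xi)$ as variables; the Jacobian $Q'(p)$ is positive and continuous. By Fatou's lemma, for almost every $p$ and every $k$, the integral over $\xi$ has lower limit $0$.

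Fix such a $p$. By \eqref{eq:third}, $\omega\tau_r+m\Delta\varphi\to\infty$ as $\xi\uparrow0$. So there are energies $\xi_j\uparrow0$ at which $\nu_k=\omega$ for some $k=k(j)$, and $\nu_k$ is smooth in $\xi$ near $\xi_j$. By \eqref{eq:point}, $\hat u_{n,k}\to\hat u_k$ locally uniformly. If $\hat u_k(p,\xi_j)\ne0$, the integrand would be at least $c/\delta_n$ on $|\xi-\xi_j|\le\delta_n$ for all large $n$. This is a contradiction.
\end{proof}

Fix $p$ as in the lemma, and fix $\gamma$ with $\pi/3<\gamma<2\beta$. The existence of $\gamma$ is the reason for the angle $\pi/6$ in definition~\ref{def:sphere}. We now regard $\xi$ as a free complex variable, and define $\Lambda$, $t$ and $\varphi$ by \eqref{eq:dt} and \eqref{eq:Qp}, with the principal root of each factor. For a large $R'>\max(R,2p)$, set
\[
\Gamma=[p,R']\cup\{R'+se^{i\beta}:s\ge0\},\qquad \Phi(\xi)=\int_\Gamma u\,e^{i(\omega t+m\varphi)}\,dt .
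\]
For $\xi>0$, the real part of $\Phi$ is the analogue of the integral in \eqref{eq:res} on a hyperbolic orbit.

\begin{proposition}\label{prop:hyp}
We have $\Re\Phi(\xi)=0$ for every $\xi>0$.
\end{proposition}

\begin{proof}
\emph{Step 1: convergence.} Let $\cU=\{\xi\ne0:|\arg\xi|<\gamma\}\cup(-\eta_0,0)$. We claim that, for $R'$ large and $\eta,\eta_0>0$ small,
\begin{equation}\label{eq:argdt}
|1+\xi\sigma_p(r)|\asymp1+|\xi||r|,\qquad c\le\arg dt\le\pi-c\qquad\text{at }r=R'+se^{i\beta},
\end{equation}
whenever $\xi\in\cU$ or $|\xi|\max(1,s)\le\eta$. By \eqref{eq:hasym}, both $\sigma_p(r)/r$ and $(h(r)-h(p))/r$ are as close to $1$ on the ray as we wish. Up to an arbitrarily small error, therefore,
\[
\arg dt=\beta+\tfrac12\arg r-\tfrac12\arg(1+\xi\sigma_p),\qquad 0\le\arg r\le\beta .
\]
There are three cases, in which we neglect such errors.
\begin{itemize}
\item If $|\xi|\max(1,s)\le\eta$, then $\xi\sigma_p$ is small and the claim is clear.
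\item If $|\arg\xi|<\gamma$, then $\xi\sigma_p$ and $1+\xi\sigma_p$ have arguments in $[-\gamma,\gamma+\arg r]$, which is contained in $(-\pi/2,3\pi/4)$. Thus $\beta-\gamma/2\le\arg dt\le(3\beta+\gamma)/2$.
\item If $-\eta_0<\xi<0$ and we are not in the first case, then $s$ is so large that $\beta/2\le\arg\sigma_p\le2\beta$. Thus $\xi\sigma_p$ lies in a closed subsector of the lower half-plane, and $\beta\le\arg dt\le(3\beta+\pi)/2$.
\end{itemize}
This proves \eqref{eq:argdt}. On the ray it follows that
\[
d\Im t\asymp|dt|\asymp\Big(\frac{|r|}{1+|\xi||r|}\Big)^{1/2}ds,\qquad |d\varphi|\lesssim|r|^{-3/2}ds .
\]
On $[p,R']$ the variations of $t$ and $\varphi$ are bounded. Since $u$ is bounded on $\Gamma$, the part of $\Phi$ beyond the point of parameter $s$ is $O(e^{-\omega\Im t(s)})$. So $\Phi$ is defined on $\cU$ and is holomorphic for $|\arg\xi|<\gamma$.

We also have $\Im t(s)\ge cs^{3/2}-C$ as long as $|\xi|\max(1,s)\le\eta$. Let $\Phi_j$ be the part of the integral with $j\le s\le j+1$, including $[p,R']$ when $j=0$. Then $\Phi_j$ is holomorphic in the \emph{full disc} $|\xi|<\eta/(j+1)$, and
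\begin{equation}\label{eq:pieces}
|\Phi_j|\le Ce^{-cj^{3/2}}\ \text{ in this disc},\qquad\Big|\Phi-\sum_{j<k}\Phi_j\Big|\le Ce^{-ck^{3/2}}\ \text{ if }\xi\in\cU,\ k\ge1,\ k|\xi|<\eta .
\end{equation}

\emph{Step 2: resonant energies.} Let $\xi$ be one of the energies of lemma~\ref{lem:res}, so close to $0$ that $\xi\in\cU$ and $a>R'$. In the sector $0<\arg(r-R')\le\beta$ we have $\Im\sigma_p>0$, because $\sigma_p'=1+O(\eps)$. So $1+\xi\sigma_p$ lies in the lower half-plane, and the integrand of $\Phi$ is holomorphic. Its singularity at the boundary point $a$ is of order $|r-a|^{-1/2}$. At infinity $dt/dr\to i/\sqrt{2|\xi|}$, so it decays exponentially. We may thus move $\Gamma$ to the real axis.

Beyond the apoastron, $dt$ and $d\varphi$ are purely imaginary. At the apoastron, $\omega t+m\varphi\in\pi\mathbb Z$ by \eqref{eq:res}. Hence $ue^{i(\omega t+m\varphi)}$ is real on $(a,\infty)$, and this interval contributes a purely imaginary number to $\Phi$. We conclude that
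\[
\Re\Phi(\xi)=\int_p^au\cos(\omega t+m\varphi)\,dt=0 .
\]

\emph{Step 3: crossing the escape energy.} The function $\Psi(\xi)=\Phi(\xi)+\overline{\Phi(\bar\xi)}$ inherits the estimates \eqref{eq:pieces}, and it vanishes on a sequence of negative energies tending to $0$. By the uniqueness lemma~\ref{lem:watson} of appendix~\ref{app:watson}, it vanishes for $|\arg\xi|<\gamma$.
\end{proof}

\begin{proof}[End of the proof of theorem~\ref{thm:nomode}]
Let $\lambda=\sqrt{2\xi}\to+\infty$. By \eqref{eq:Qp},
\[
\lambda\,dt=\frac{r\,dr}{\sqrt{r^2-p^2}}\Big(1+\frac1{\xi\sigma_p(r)}\Big)^{-1/2}.
\]
On the ray this is $(1+O(1/|r|))\,dr$, uniformly in $\xi\ge1$. There $|t|\lesssim|r|/\lambda$, and $\Im t\ge cs/\lambda$ by \eqref{eq:argdt}. Pointwise on $\Gamma$, we have $t\to0$ and $e^{i\varphi}\to(p+i\sqrt{r^2-p^2})/r$.

Insert the expansion of proposition~\ref{prop:analytic}. If $l=0$, then $m=0$, and splitting the ray at $s=\lambda$ gives $\lambda\Phi=c_0\log\lambda+O(1)$. Proposition~\ref{prop:hyp} then forces $c_0=0$. Thus $u=O(|r|^{-1-\kappa/2})$ on $\Sigma$ for every $l$. We can now pass to the limit in $\lambda\Phi$ by dominated convergence, and move $\Gamma$ back to the real axis. Taking real parts, we obtain
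\[
\int_p^\infty u(r)\Big(\frac pr\Big)^m\frac{r\,dr}{\sqrt{r^2-p^2}}=0\qquad\text{for almost every }p>0 .
\]
This is an integral along a straight line with impact parameter $p$. Multiply it by $p^{-1-m}(p^2-s^2)^{-1/2}$ and integrate over $p>s$, for any $s>0$. Since
\[
\int_s^r\frac{dp}{p\sqrt{(p^2-s^2)(r^2-p^2)}}=\frac\pi{2sr},
\]
Fubini's theorem gives $\int_s^\infty u(r)r^{-m}dr=0$. Hence $u=0$. As $Y$ was arbitrary, $U=0$.
\end{proof}

\subsection{Damping and scattering}\label{sec:proof}

\begin{proposition}\label{prop:sing}
Let $g\in H_2$ belong to the singular subspace of $S$ and be orthogonal to $\ker S$. Then $J^*g=0$, $Ng=0$ and $e^{-itS}g=e^{-itP}g$ for all $t$.
\end{proposition}

\begin{proof}
By density, we may assume that $g$ has a given degree $l$, and that its spectral measure $\mu$ is supported in a compact subset of $\mathbb R\setminus\{0\}$. On the cyclic subspace $H_g\simeq L^2(\mu)$ generated by $g$, both $S$ and $S^{-1}$ are bounded. For $k\in H_g$, put $\tilde k=k+NS^{-1}k$. By \eqref{eq:SN} and $L\cN=0$, we have $PL\tilde k=\widetilde{Sk}$.

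The map $k\mapsto U_{\tilde k}$ is Hilbert--Schmidt by lemma~\ref{lem:basic}. So there is a function $\mathsf U\in L^2(\mu;X)$ such that $U_{\tilde k}=\int f\,\mathsf U\,d\mu$ when $k=f(S)g$. Let $I_\delta=(\omega-\delta,\omega+\delta)$. As $\mu$ is singular, the Lebesgue differentiation theorems give, for $\mu$-almost every $\omega$ and as $\delta\to0$,
\[
\frac{\mu(I_\delta)}\delta\longrightarrow\infty,\qquad\frac1{\mu(I_\delta)}\int_{I_\delta}\mathsf U\,d\mu\longrightarrow\mathsf U(\omega)\quad\text{in }X .
\]
Take $k_\delta=\mathbf 1_{I_\delta}(S)g/\mu(I_\delta)$. Then $\|\tilde k_\delta\|\lesssim\mu(I_\delta)^{-1/2}$ and $\|(PL-\omega)\tilde k_\delta\|\lesssim\delta\,\mu(I_\delta)^{-1/2}$. So the $\tilde k_\delta$ satisfy \eqref{eq:quasi}, and theorem~\ref{thm:nomode} gives $\mathsf U(\omega)=0$.

Therefore $J^*\tilde k=0$ for all $k\in H_g$. Since $\cN$ lies in the range of $J$, this implies $\tilde k\perp\cN$, that is, $NS^{-1}k=0$. Thus $N$ and $J^*$ vanish on $H_g$, and $S=P$ on $H_g$ by \eqref{eq:SN}.
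\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:main}]
Let $g_0$ be the orthogonal projection of $g_{\rm in}$ onto $\ker P$, and set $g_\infty=g_0-M^{-1}\Pi Lg_0$. Then $Lg_\infty$ is orthogonal to $H_2$ and to $\cN$. So $PLg_\infty=0$, and $g_\infty$ is stationary. Also $\langle g_\infty,v_j\rangle=\langle Lg_\infty,v_j\rangle=0$. The $v_j$ form an orthonormal basis of $\ker S$, so
\[
g_{\rm in}=g_\infty+x_0\cdot\nabla\psi+V\cdot v+g_{\rm s}+g_{\rm ac}.
\]
Here $g_{\rm s}$ is as in proposition~\ref{prop:sing}, and $g_{\rm ac}$ lies in the absolutely continuous subspace of $S$. By \eqref{eq:SN},
\[
g(t)=g_\infty+x_c(t)\cdot\nabla\psi+V\cdot v+e^{-itP}g_{\rm s}+e^{-itS}g_{\rm ac},
\]
where $x_c(0)=x_0$ and $(\dot x_c-V)\cdot\nabla\psi=-iNe^{-itS}g_{\rm ac}$. The terms $V\cdot v$ and $e^{-itP}g_{\rm s}$ create no field. By the Riemann--Lebesgue lemma, $e^{-itS}g_{\rm ac}$ tends weakly to $0$. Since $N$ and $J^*$ are compact, we obtain $\dot x_c\to V$ and \eqref{eq:damp}. The last two assertions of the theorem follow from the construction, because $\cN$ and $\ker S$ have degree $1$.

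For \eqref{eq:scat}, it remains to show that $e^{itP}e^{-itS}g_{\rm ac}$ converges. By uniform boundedness we may work in one degree $l$. We use Pearson's theorem \cite{Pearson}: if $A_1,A_2$ are self-adjoint, $I$ is a bounded operator between their spaces and $A_1I-IA_2$ is of trace class, then $e^{itA_1}Ie^{-itA_2}$ converges strongly on the absolutely continuous subspace of $A_2$. Take $I=(P-i)^{-1}|_{H_2}$. By \eqref{eq:SN} and lemma~\ref{lem:basic},
\[
PI-IS=P(P-i)^{-1}JJ^*+(P-i)^{-1}N
\]
is of trace class. Moreover $I-(S-i)^{-1}=-(PI-IS)(S-i)^{-1}$ is compact. So $e^{itP}e^{-itS}(S-i)^{-1}k$ converges for every absolutely continuous $k$. The vectors $(S-i)^{-1}k$ are dense in the absolutely continuous subspace. Hence \eqref{eq:scat} holds with $g_+=g_{\rm s}+\lim e^{itP}e^{-itS}g_{\rm ac}\in H_1$.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{The spectrum of Antonov's operator}

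The part $g_-$ of a solution which is odd in $v$ satisfies $\partial_t^2g_-+Ag_-=0$. Here $A=PLP$ is Antonov's operator, which is self-adjoint on the odd functions of $H$.

\begin{theorem}\label{thm:spectrum}
Consider an extended isotropic sphere for which $F$ is real analytic on $(\psi(0),0)$. The kernel of $A$ is spanned by $v_1,v_2,v_3$ and the odd first integrals. On its orthogonal complement, $A$ has purely absolutely continuous spectrum.
\end{theorem}

\begin{proof}
By \eqref{eq:varrho} and Poisson's equation, $\psi$ is real analytic for $r>0$. By \eqref{eq:Qpa}, $\tau_r$ and $\Delta\varphi$ are then real analytic on the connected set $\{0<p<a\}$. In action-angle variables \cite[sec.~3.5]{BT}, $P$ is a direct sum of multiplications by the frequencies $(2\pi k+m\Delta\varphi)/\tau_r$, with $k,m\in\mathbb Z$. By \eqref{eq:third}, each of them tends to $0$ as $a\to\infty$. So either it vanishes identically, or its gradient is nonzero almost everywhere. Hence $P$ is absolutely continuous on $H_1$.

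A vector $g$ as in proposition~\ref{prop:sing} has the same spectral measure for $S$ and for $P$, so it is zero. Thus $S$ is absolutely continuous on the orthogonal complement of the $v_j$. Finally, $A$ vanishes on the odd elements of $\ker P$. The odd elements of $H_1$ belong to $H_2$, and on them $M=1$ and $A=S^2$.
\end{proof}

\subsection{The isochrone and Plummer spheres}

\begin{corollary}\label{cor:iso}
Theorems~\ref{thm:main} and \ref{thm:spectrum} hold for the isotropic isochrone sphere and for Plummer's sphere, whose potentials are
\[
\psi_{\rm he}(r)=-\frac1{b+\sqrt{b^2+r^2}},\qquad\psi_{\rm pl}(r)=-\frac1{\sqrt{b^2+r^2}},\qquad b>0 .
\]
\end{corollary}

\begin{proof}
By scaling we take $b=1$. For the isochrone, put $s=\sqrt{1+r^2}$ and $y=-\psi_{\rm he}\in(0,\frac12]$. Then
\[
4\pi\rho_0=\frac{2s+1}{s^3(1+s)^2}=\frac{y^4(2-y)}{(1-y)^3}=\sum_{n\ge4}\frac{n(n-3)}2\,y^n .
\]
Since $\int(-\xi)_+^{n-3/2}dv=(2\pi)^{3/2}\,\Gamma(n-\frac12)\,y^n/n!$, the distribution function is
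\[
F(\xi)=\frac1{8\pi(2\pi)^{3/2}}\sum_{n\ge4}\frac{n(n-3)\,n!}{\Gamma(n-\frac12)}\,(-\xi)^{n-3/2}.
\]
This series converges for $|\xi|<1$ and has positive coefficients. So $F$ is analytic, $w>0$ on $[-\frac12,0)$, and $w=O(|\xi|^{3/2})$ in the required sector. For Plummer's sphere, $4\pi\rho_0=3y^5$, and $F$ is a positive multiple of $(-\xi)^{7/2}$.
\end{proof}

This gives a precise sense to the idea that a cluster can settle into an isochrone state. The dipole waves computed in \cite{FP} may be very long-lived, but no oscillation of any degree lasts forever. At the same time, linear damping does not single out the isochrone. The only trace of isochrony in the proof is the asymptotic Kepler law \eqref{eq:third}, which all extended isotropic spheres share.

\section{Conclusion}

We have studied the Vlasov--Poisson system linearized around isolated isotropic spheres of infinite extent, with full self-gravity and arbitrary perturbations. Our findings are the following.
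\begin{enumerate}
\item H\'enon's chords extend to orbits with complex apsides, on which the resonances leave the real axis (lemma~\ref{lem:phase}). As a consequence, the potential of an undamped mode is analytic in a sector at infinity (proposition~\ref{prop:analytic}).
\item The resonance conditions pass from weakly bound orbits to hyperbolic orbits (proposition~\ref{prop:hyp}). No mode or quasi-mode of nonzero real frequency can therefore carry a gravitational field (theorem~\ref{thm:nomode}).
\item Up to a stationary solution and a motion of the center, every perturbation scatters to free transport and its field tends to zero (theorem~\ref{thm:main}).
\item The isochrone and Plummer spheres are linearly asymptotically stable in this sense. Their Antonov operators have no singular spectrum apart from the kernel (theorem~\ref{thm:spectrum} and corollary~\ref{cor:iso}).
\end{enumerate}

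These results are linear, and they give no rate of decay. No rate can hold uniformly on the energy space, because $e^{-itS}$ is unitary. Rates for smooth data, the nonlinear problem, and models with a central cusp or with anisotropic velocities are not treated here.

\section*{Appendix}
\appendix

\section{Positivity of the energy}\label{app:antonov}

\begin{proof}[Proof of lemma~\ref{lem:antonov}]
The operator $1-M$ is compact. It is therefore enough to show that $\langle Lg,g\rangle\ge0$ on $H_1$, with equality only on $\cN$. We treat each degree separately.

\emph{Degrees $l\ge1$.} The function $y=\psi'>0$ solves $-r^{-2}(r^2y')'+2y/r^2=4\pi Wy$. For $u\in C_c^\infty(0,\infty)$, an integration by parts gives
\[
4\pi\big(\|u\|_X^2-\|Ju\|_H^2\big)=\int_0^\infty\Big(r^2y^2\big|(u/y)'\big|^2+\big(l(l+1)-2\big)|u|^2\Big)dr .
\]
By density and Fatou's lemma, the left side dominates the right side for every $u\in X_Y$. So $\|J\|\le1$ in these degrees, and $L\ge0$. If $\langle Lg,g\rangle=0$, then $g=JU$ with $U=J^*g$ and $\|JU\|_H=\|U\|_X$. This forces $l=1$ and a radial profile proportional to $\psi'$, that is, $g\in\cN$.

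\emph{Degree $0$.} A radial function depends on $(\xi,\Lambda)$ and on the time $t\in\mathbb R/\tau_r\mathbb Z$ elapsed since the periastron. In these variables $D=\partial_t$. The operator $L$ preserves parity in $v$ and is the identity on odd functions, so we consider an even $g\in H_1$. By Fourier expansion in $t$, it is a limit of functions $Dk$, where $k$ is a finite sum of terms $k_j(\xi,\Lambda)\sin(2\pi jt/\tau_r)$ with $k_j$ continuous and compactly supported in $\{0<p<a\}$.

For such a $k$, we have $\langle Dk,JU\rangle=-\int wk\,v\cdot\nabla\bar U\,dx\,dv$. The Cauchy--Schwarz inequality gives $\|J^*Dk\|_X^2\le\int4\pi\rho_0|k|^2w\,dx\,dv$. Along an orbit, $y=r\dot r$ solves $\ddot y+(4\pi\rho_0+\psi'/r)y=0$. It is positive on $(0,\tau_r/2)$ and vanishes at both ends. Hence $0$ is the lowest Dirichlet eigenvalue of $-\partial_t^2-4\pi\rho_0-\psi'/r$ on this interval. As $k$ also vanishes at both ends, integration over all orbits gives
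\[
\langle LDk,Dk\rangle\ge\int\big(|Dk|^2-4\pi\rho_0|k|^2\big)w\,dx\,dv\ge\int\frac{\psi'}r|k|^2w\,dx\,dv .
\]
Thus $\langle Lg,g\rangle\ge0$. In case of equality, the approximating functions $k$ tend to $0$ in $L^2$ over every compact set of orbits. All the Fourier coefficients of $g=\lim Dk$ then vanish, and $g=0$.
\end{proof}

\section{Analyticity of the potential in the halo}\label{app:halo}

\begin{lemma}\label{lem:halo}
For every $\beta_2<\beta_0$ there is $R_0$ such that $h$ extends holomorphically to $\{|\arg r|<\beta_2,\ \Re r>R_0\}$, where $h(r)=r+O(|r|^{1-\kappa})$.
\end{lemma}

\begin{proof}
The function $n=-r\psi$ satisfies $n''=-4\pi r\varrho(n/r)$, with $n\to1$ and $n'\to0$ at infinity. Hence
\[
n(r)=1-4\pi\int_0^\infty s(r+s)\,\varrho\Big(\frac{n(r+s)}{r+s}\Big)ds .
\]
By \eqref{eq:varrho}, $\varrho$ is holomorphic for $0<|y|<\xi_0$ and $|\arg y|<\beta_0$, with $\varrho=O(|y|^{3+\kappa})$ and $\varrho'=O(|y|^{2+\kappa})$. Consider the holomorphic functions on the stated domain with $|n-1|\le\frac12\sin(\beta_0-\beta_2)$. For these, the right side is $1+O(|r|^{-\kappa})$, and its Lipschitz constant in the supremum norm is $O(R_0^{-\kappa})$. For large $R_0$ it therefore has a unique fixed point. The same contraction argument on the real half-line identifies this fixed point with $-r\psi$. Finally $h=rn$.
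\end{proof}

\section{A uniqueness lemma}\label{app:watson}

\begin{lemma}\label{lem:watson}
Let $\pi/3<\gamma<\pi/2$ and $\cU=\{\xi\ne0:|\arg\xi|<\gamma\}\cup(-\eta_0,0)$. Let $\Psi$ be a function on $\cU$ which is holomorphic for $|\arg\xi|<\gamma$. Suppose that there are functions $\Psi_j$, $j\ge0$, holomorphic and bounded by $Ce^{-cj^{3/2}}$ in the discs $|\xi|<\eta/(j+1)$, such that
\[
\Big|\Psi(\xi)-\sum_{j<k}\Psi_j(\xi)\Big|\le Ce^{-ck^{3/2}}\qquad(\xi\in\cU,\ k\ge1,\ k|\xi|<\eta).
\]
If $\Psi$ vanishes on a sequence of points of $\cU$ tending to $0$, then $\Psi=0$ for $|\arg\xi|<\gamma$.
\end{lemma}

\begin{proof}
The Taylor coefficient of order $\nu$ of $\Psi_j$ is bounded by $Ce^{-cj^{3/2}}((j+1)/\eta)^\nu$. Let $b_\nu$ be the sum of these coefficients over $j$. Given a small $\xi\in\cU$ and $n\ge1$, put $k=\lfloor\eta/(2|\xi|)\rfloor$ and $x_j=(j+1)|\xi|/\eta$.

For $j<k$ we have $x_j\le1/2$. So $\Psi_j(\xi)$ differs from its Taylor polynomial of degree $n-1$ by at most $2Ce^{-cj^{3/2}}x_j^n$. For $j\ge k$ we have $2x_j\ge1$, and the Taylor polynomial itself is at most $2Ce^{-cj^{3/2}}(2x_j)^n$. The error in the hypothesis is at most $Ce^{-ck^{3/2}}(2x_k)^n$. Adding these bounds, we get
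\[
\Big|\Psi(\xi)-\sum_{\nu<n}b_\nu\xi^\nu\Big|\le3C\sum_{j\ge0}e^{-cj^{3/2}}(2x_j)^n\le C'\big(C'n^{2/3}|\xi|\big)^n,
\]
with $C'$ independent of $n$ and $\xi$.

If some $b_\nu$ were nonzero, the first such coefficient would prevent $\Psi$ from vanishing near $0$. So all the $b_\nu$ vanish. Taking $n=\lfloor(eC'|\xi|)^{-3/2}\rfloor$, we find $|\Psi(\xi)|\le C''\exp(-c'|\xi|^{-3/2})$ for small $\xi\in\cU$.

Since $3\gamma/2>\pi/2$, the function $\zeta\mapsto\Psi(\zeta^{-2/3})$ is holomorphic on a closed half-plane $\Re\zeta\ge\zeta_0$, where it is $O(e^{-c'|\zeta|})$. A nonzero bounded holomorphic function $f$ on such a half-plane satisfies $\int\log|f(\zeta_0+is)|\,(1+s^2)^{-1}ds>-\infty$, which excludes this decay. Hence $\Psi$ vanishes in the sector.
\end{proof}

\end{document}
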